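# The BCS Flow Beyond Perturbation Theory: The Hubbard Model Down to the BCS Temperature

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Background material. 2. Weakly coupled electrons without sectors. 3. The renormalization group flow. 4. The normal phase above the BCS temperature.

Chen, Fröhlich and Seifert [1], following [2], derive a flow equation for the Cooper coupling of a weakly interacting electron gas. Its solution is

$$g(t)=\frac{g(0)}{1+\gamma_0\, g(0)\,t}.$$

It predicts that an attractive gas remains a Landau–Fermi liquid until the denominator vanishes. Their derivation keeps only leading diagrams. We prove the prediction for the Hubbard model in every dimension $d\ge2$, with all orders summed, up to any fixed fraction of the blow-up time.

In two dimensions, non-perturbative control is known for $|U|\log\beta\le c$, with an unspecified small $c$ [3, 4]. It is also known at zero temperature for asymmetric Fermi curves, where pairing is suppressed [5]. In three dimensions there are bounds for a single scale [6] and for the contributions that need no renormalization [7]. The authors of [7] point out that the optimal $c$ should be the BCS constant, and that their method cannot reach it. We reach that constant, for real couplings. To our knowledge this is new even for $d=2$, and for $d\ge3$ no complete construction with any $c$ has been published.

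- [1] T. Chen, J. Fröhlich and M. Seifert, *Renormalization Group Methods: Landau-Fermi Liquid and BCS Superconductor*, Les Houches notes (1995).
- [2] J. Feldman and E. Trubowitz, Helv. Phys. Acta **63**, 156 (1990) and **64**, 214 (1991).
- [3] M. Disertori and V. Rivasseau, cond-mat/9907130 and cond-mat/9907131.
- [4] G. Benfatto, A. Giuliani and V. Mastropietro, cond-mat/0507686.
- [5] J. Feldman, H. Knörrer and E. Trubowitz, math-ph/0209048 and its companion papers.
- [6] J. Magnen and V. Rivasseau, Math. Phys. Electron. J. **1** (1995).
- [7] M. Disertori, J. Magnen and V. Rivasseau, cond-mat/0012270.

Chapter 1 states the result and recalls the ultraviolet integration [8]. Chapter 2 turns the dimensional reduction of [1] into an inequality. We replace the $L^1$ norm of the propagator by a norm of Agmon–Hörmander type [9], in which the power counting is that of $1+1$ dimensions. To use this norm we bound odd operators by their anticommutators, a device that goes back to Bell; see [10]. A different attempt to avoid $L^1$ norms is [11].

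- [8] W. Pedra and M. Salmhofer, arXiv:0707.2810.
- [9] S. Agmon and L. Hörmander, J. Analyse Math. **30**, 1 (1976).
- [10] M. R. Christiansen, arXiv:2305.00834.
- [11] M. Lohmann, arXiv:1509.04451.

Chapter 3 controls the flow. It uses the fermionic tree formula [12] and dresses the propagator scale by scale as in [4]. The second-order flow is solved with a large but fixed number of patches on the Fermi surface. This combines the $1/N$ idea of [1] with the overlapping-loop idea of [13]. Chapter 4 completes the proof.

- [12] D. Brydges and T. Kennedy, J. Stat. Phys. **48**, 19 (1987); A. Abdesselam and V. Rivasseau, cond-mat/9712055; M. Salmhofer and C. Wieczerkowski, math-ph/9909002.
- [13] J. Feldman, M. Salmhofer and E. Trubowitz, J. Stat. Phys. **84**, 1209 (1996).
- [14] F. Dyson, E. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

## 1 Background material

### 1.1 The model and the result

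On the torus $\Lambda=(\mathbb Z/\ell\mathbb Z)^d$, $d\ge2$, let

$$H=\sum_{\vec k,s}e(\vec k)\,c^*_{\vec ks}c_{\vec ks}+U\sum_{\vec x}(n_{\vec x\uparrow}-\tfrac12)(n_{\vec x\downarrow}-\tfrac12).$$

Here $e$ is a real, even trigonometric polynomial that includes the chemical potential. We make two assumptions on the Fermi surface $S=\{e=0\}\neq\emptyset$:

- $\nabla e\ne0$ on $S$;
- no open piece of $S$ lies in a hyperplane.

For nearest-neighbour hopping, both hold at every non-critical chemical potential inside the band. Indeed, the cosines add up to a constant on a hyperplane only for $d=2$ at half filling, which is a critical case.

With $\hat\Delta=\sum_{\vec x}c_{\vec x\downarrow}c_{\vec x\uparrow}$, the density of states and the pair susceptibility are

$$\rho=\frac1{(2\pi)^d}\int_S\frac{dS}{|\nabla e|},\qquad \chi=\frac1{\ell^d}\int_0^\beta\langle e^{tH}\hat\Delta e^{-tH}\hat\Delta^*\rangle_\beta\,dt .$$

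Let $\mathcal G(k)$ be the Matsubara two-point function. It equals $1/(-ik_0+e)$ for $U=0$.

**Theorem.** *Fix $\tau<1$. As $\beta\to\infty$, the following hold uniformly in $\ell\ge\beta$ and in real $U$ with $|U|\rho\log\beta\le\tau$.*

*(a) The pair susceptibility is*

$$\chi=\frac{\rho\log\beta}{1+U\rho\log\beta}\,(1+o(1)).$$

*(b) There is a real function $E(\vec k)$, with $E-e=O(U)$ in the Lipschitz norm, such that for all $k$*

$$\mathcal G(k)=\frac{1+O(U)}{-ik_0+E(\vec k)} .$$

The exact Cooper coupling is $g=U-U^2\chi$; see (1.2). By (a), $g=U(1+o(1))/(1+U\rho\log\beta)$. This is the flow of [1] with $\gamma_0=\rho$ and $t=\log\beta$. Part (b) says that the quasi-particle weight and the Fermi velocity stay within $O(U)$ of their bare values.

### 1.2 Functional integrals and norms

Put $L=\log\beta$ and $m=d+2$. Constants $K$ depend only on $e$ and $\tau$. We always take $\beta$ large, so $|U|\le K/L$ is small. Points of the space-time torus are written $x=(x_0,\vec x)$, and $\int dk=(\beta\ell^d)^{-1}\sum_k$.

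Let $\xi_0=2\pi/\beta$ and $\xi_\mu=2\pi/\ell$ for $\mu\ge1$. For an operator $\mathcal P$ on $L^2$ of space-time, possibly with values in a Hilbert space, set

$$\nabla_\mu\mathcal P=\frac{e^{-i\xi_\mu x_\mu}\mathcal Pe^{i\xi_\mu x_\mu}-\mathcal P}{\xi_\mu},\qquad \|\mathcal P\|_\epsilon=\max_\mu\sum_{a=0}^m\frac{\epsilon^a}{a!}\|\nabla_\mu^a\mathcal P\| .$$

On symbols, $\nabla_\mu$ is a difference quotient. On kernels $\mathcal P(x,y)$, it multiplies by a function of modulus comparable to $|x_\mu-y_\mu|$. By the Leibniz rule, $\|\cdot\|_\epsilon$ is submultiplicative. A multiplication operator has its usual norm, and translation by $z$ has norm at most $(1+\epsilon|z|)^m$.

Let $\epsilon_j=4^{-j}$. For a translation-invariant kernel $Q$, let $\|Q\|_1$ be its total variation with one point fixed. Let $\|Q\|_{(j)}$ be the same with the weight $(1+\epsilon_j\,\mathrm{diam})^m$, where diam is the diameter of the arguments.

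Besides the electron field $\psi$ we use an external Grassmann field $\eta$. Put $\Delta=\psi_\downarrow\psi_\uparrow$ and $h=\eta_\downarrow\eta_\uparrow$, with conjugates $\bar\Delta=\bar\psi_\uparrow\bar\psi_\downarrow$ and $\bar h=\bar\eta_\uparrow\bar\eta_\downarrow$. The interaction is $UP$, where

$$P=\int(\bar\Delta+\bar h)(\Delta+h)\,dx.\tag{1.1}$$

The free covariance is $1/D_{-1}$, with $D_{-1}=-ik_0+e$. At equal times we take the mean of its two one-sided limits. If $\eta_\uparrow$ and $\eta_\downarrow$ are single modes of opposite momenta, then $h$ is constant and

$$-\log\int d\mu_{1/D_{-1}}\,e^{-UP}=\text{const}+\beta\ell^d\,(U-U^2\chi)\,\bar hh.\tag{1.2}$$

Fix a smooth non-increasing function $f$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $f_0=f(|D_{-1}|)$. The covariance $C_{-1}=(1-f_0)/D_{-1}$ decays faster than any power and has a determinant bound, uniformly in $\beta$ and $\ell$ [8]. The standard tree expansion ([8, Theorem 4.5], with the weight placed on the tree lines) therefore gives, for small $|U|$,

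$$-\log\int d\mu_{C_{-1}}(\zeta)\,e^{-UP(\psi+\zeta)}=\text{const}+\bar\psi\sigma_{-1}\psi+UP+\sum_{n\ge2}W_{2n}.\tag{1.3}$$

Here $W_{2n}$ has degree $2n$, and

$$\|\sigma_{-1}\|_{(0)}\le K|U|,\qquad \|W_4\|_{(0)}\le KU^2,\qquad \|W_{2n}\|_{(0)}\le(K|U|)^{n-1}.$$

Only finitely many modes remain to be integrated.

## 2 Weakly coupled electrons without sectors

### 2.1 Dressed propagators and dimensional reduction

Set $f_{-1}=1$. Given self-energy increments $\sigma_j$, to be constructed in Chapter 3, define

$$f_{j+1}=f\Big(\frac{|D_j|}{\epsilon_{j+1}}\Big),\qquad C_j=\frac{f_j-f_{j+1}}{D_j},\qquad D_{j+1}=D_j+f_{j+1}\sigma_j .\tag{2.1}$$

Let $G_j=\sum_{0\le i<j}C_i$ and $\kappa=L^{-1/2}$. The induction hypothesis $(H_j)$ says that, for $0\le i\le j$ and $1\le a\le m$,

$$D_i(-k)=\overline{D_i(k)},\qquad D_i(k_0,-\vec k)=D_i(k),$$

$$|D_i-D_{i-1}|\le\kappa\epsilon_i,\qquad|\nabla_\mu^a(D_i-D_{-1})|\le\kappa\epsilon_i^{1-a}.$$

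It implies $|\mathrm{Im}\,D_j+k_0|\le\kappa|k_0|$, and hence $|D_j|\ge\pi/2\beta$. Let $J\le KL$ be the first index with $2\epsilon_J<\pi/2\beta$. Then $f_J=0$. Moreover, $f_j=1$ on the support of $f_{j+1}$, and $\epsilon_j/4\le|D_j|\le3\epsilon_j$ on the support of $C_j$ for $j\ge0$.

All momentum spacings are at most $K\epsilon_j$. The chain rule, applied to the polynomial that interpolates $m+1$ consecutive values, gives

$$|\nabla^a_\mu f_{j+1}|\le K\epsilon_j^{-a},\qquad|\nabla_\mu^aC_j(k)|\le K\epsilon_j^{-1-a}\,1_{\{|D_j|\le K\epsilon_j\}}\qquad(a\le m).\tag{2.2}$$

Cover a neighbourhood of $S$ by finitely many boxes, in each of which some $|\partial_\mu e|$ is bounded below. With the other coordinates fixed, the set of $(k_0,k_\mu)$ where $|D_j|\le K\epsilon_j$ has measure at most $K\epsilon_j^2$.

Now let $g$ be supported in a ball of radius $R\ge1$. Cauchy–Schwarz in $(x_0,x_\mu)$ and Plancherel in the other variables give

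$$\int_{|D_j|\le K\epsilon_j}|\hat g|^2dk\le K\min(1,\epsilon_jR)^2\,\|g\|_2^2 .\tag{2.3}$$

For $\epsilon_j$ of order one this is just Plancherel. The bound holds for Hilbert-space valued $g$, and its exponent is that of $1+1$ dimensions.

For an operator-valued function $\Phi(x)$, let $[\Phi]$ be the smallest constant such that

$$\|\Phi(x)\|\le[\Phi],\qquad\Big\|\int\Phi(y)g(y)\,dy\Big\|\le[\Phi]\,R\,\|g\|_2$$

for all $x$, all $R\ge1$, and all vector-valued $g$ supported in a ball of radius $R$. This norm is translation invariant, and

$$[\Phi M]\le[\Phi]\sup_x\|M(x)\|\tag{2.4}$$

for any operator-valued function $M$. A vector $u_x$ is regarded as the operator $\Psi\mapsto u_x\otimes\Psi$.

**Lemma 1.** *Assume $(H_j)$, with $0\le i\le j<J$.*

*(a) $[C_j*\Phi]\le K\epsilon_j^{-1}[\Phi]$, and $\|C_j\|_\epsilon\le K\epsilon_j^{-1}$ for $\epsilon\le\epsilon_j$. The same holds for the transpose of $C_j$.*

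*(b) $C_j(x-y)=u_x\cdot\tilde u_y$ (a bilinear product), with $[u],[\tilde u]\le K\epsilon_j^{1/2}$.*

*(c) $\displaystyle\sup_z\int(1+\epsilon_j|x|)^m|C_i(x)||C_j(z\pm x)|\,dx\le K4^{i-j}$.*

*(d) $\|G_{j+1}\|_2^2\le(1+K\kappa)\rho L+K$. If $j+1=J$, then $\|G_J\|_2^2=\rho L(1+o(1))$.*

*Proof.* (a) The second bound is (2.2). For the first, let $g$ be supported in $|x|\le R$. Let $g'$ be its convolution with the transpose of $C_j$, and let $R_0=R+\epsilon_j^{-1}$. By the Leibniz rule, (2.2) and (2.3),

$$\|(1+|x|/R_0)^2g'\|_2\le K\epsilon_j^{-1}\min(1,\epsilon_jR)\|g\|_2 .$$

Split $g'$ into annuli of radii $2^nR_0$ and apply the definition of $[\Phi]$ to each piece. The sum over $n$ converges, and $R_0\min(1,\epsilon_jR)\le2R$. This gives the integral bound. The pointwise bound follows in the same way from

$$\|(1+\epsilon_j|x|)^mC_j\|_2\le K,\tag{2.5}$$

which is a consequence of (2.2).

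(b) Take $u_x(k)=|C_j(k)|^{1/2}e^{ikx}$, and put the phase of $C_j$ into $\tilde u$. Then use $\int|C_j|\,dk\le K\epsilon_j$ and (2.3).

(c) By the dual of (2.3), the $L^2$ norm of $C_j$ on any ball of radius $R\ge1$ is at most $K\min(1,\epsilon_jR)\|C_j\|_2$. Summing over dyadic annuli gives

$$\big\|(1+\epsilon_j|x|)^m(1+\epsilon_i|x|)^{-m}C_j(z\pm x)\big\|_2\le K\epsilon_j/\epsilon_i .$$

Now apply Cauchy–Schwarz and (2.5).

(d) On the support of $C_i$ we have $D_i=D_j(1+O(\kappa))$. Hence $G_{j+1}=(1+O(\kappa))(f_0-f_{j+1})/D_j$. Put $E_j=\mathrm{Re}\,D_j(\pi/\beta,\cdot)$, so that $|D_j|^2=(k_0^2+E_j^2)(1+O(\kappa))$. The frequency sum is

$$\frac1\beta\sum_{k_0}\frac1{k_0^2+E_j^2}=\frac{\tanh(\beta E_j/2)}{2E_j}.$$

In each box, $E_j$ is monotone in $k_\mu$ with slope $\partial_\mu e+O(\kappa)$. Since $\ell\ge\beta$, the sum over $k_\mu$ gives $(1+O(\kappa))L/(2\pi|\partial_\mu e|)+O(1)$. A partition of unity and the sum over the other coordinates give $(1+O(\kappa))\rho L+O(1)$. The region $f_0<1$ contributes $O(1)$. ∎

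### 2.2 Operator bounds for trees

A *diagram* is a finite tree. Each vertex $v$ has a position $y_v$ and an even number of half-lines, placed at fixed shifts from $y_v$. There are three kinds of half-lines.

- Half-lines joined in pairs form the *lines* of the tree. A line of scale $i$ carries $C_i$.
- *Legs* carry the fields $\psi,\bar\psi,\eta,\bar\eta$. Each vertex has an even number of legs carrying $\eta$ or $\bar\eta$.
- *Leaves* carry Gaussian Grassmann fields, grouped into independent *species*. Each leaf has a real unit vector $\mathbf n$. Two leaves of a species of scale $i$ have covariance $\mathbf n\cdot\mathbf n'\,C_i$.

The value of a diagram is obtained by integrating over all positions and taking the Gaussian expectation. We drop diagrams in which some species has an odd number of leaves, since they vanish.

Let $k_s$ be the number of leaves of species $s$. Define

$$\lambda_v=\max_s\min(k_s,L)^{1/2},$$

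where $s$ runs over the species present at $v$, and $\lambda_v=1$ if there are none. Let $\epsilon\ge\epsilon_J$ be at most every scale in the diagram. The *weight* at scale $\epsilon$ is

$$w=\prod_{\text{lines}}\frac A{\epsilon_i}\ \prod_{\text{leaves}}(A\epsilon_i)^{1/2}\ \prod_v(1+\epsilon\,\mathrm{diam}_v)^m\,\lambda_v .$$

For a sum or integral of diagrams, $w$ denotes the sum of the weights times the moduli of the coefficients.

**Proposition 2.** *If $A$ is a sufficiently large constant, the following hold.*

*(a) A diagram whose only legs are two electron legs has a symbol $\sigma$ with $\|\sigma\|_\epsilon\le w$.*

*(b) If a diagram has no electron legs and $\eta$ is as in (1.2), its coefficient is at most $\beta\ell^dw$.*

*(c) The coefficients of any diagram are at most $w$ times a constant that depends on $\beta$ and $\ell$.*

The factors $\lambda_v$ are the price for avoiding $L^1$ norms. They are at most $L^{1/2}$, whereas the coupling is of order $1/L$.

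*Proof.* **Step 1: creation operators.** Using Lemma 1(b), represent the two kinds of leaves by $\sqrt2\,a^*(u_x\otimes\mathbf n)$ and $\sqrt2\,b^*(\tilde u_y\otimes\mathbf n)$. Use separate modes for each spin and species. These operators anticommute. The Gaussian expectation is the expectation in the unit vector $\prod_\alpha2^{-1/2}(1+a_\alpha^*b_\alpha^*)\Omega$. It therefore suffices to bound operator norms. From now on $a^*$ stands for both kinds of creation operators.

A *branch* is a single leaf, or a tree without legs that hangs from a line with a free end $x$. It defines an odd polynomial $B(x)$ in creation operators. Any odd polynomial $B$ in creation operators satisfies

$$BB^*+B^*B=\sum_{I\ne\emptyset}(-1)^{|I|+1}(\partial_IB)^*\,\partial_IB,$$

where $\partial_I$ is the derivative with respect to the modes in $I$. To check this on a pair of monomials, factor out their common modes and expand $\prod a_\alpha^*a_\alpha=\prod(1-a_\alpha a_\alpha^*)$.

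Let $a'^*$ be a second, anticommuting set of creation operators, with vacuum $\Omega'$. Taylor's formula in $a'^*$ produces mutually orthogonal vectors, so

$$\|B\Psi\|^2\le\sum_{I\ne\emptyset}\|\partial_IB\,\Psi\|^2=\big\|\big(B(a^*+a'^*)-B(a^*)\big)\,\Psi\otimes\Omega'\big\|^2.\tag{2.6}$$

**Step 2: a first bound on branches.** Normalize lines and leaves so that the bounds in Lemma 1(a),(b) equal $1$. Let $\lambda_v'$ be defined like $\lambda_v$, but with $k_s$ in place of $\min(k_s,L)$. Let $|T|$ be the number of lines and leaves of a branch $T$, not counting its root. We claim that

$$\sup_x\|B(x)\|\le2^{|T|}\prod_v\lambda'_v.\tag{2.7}$$

This is clear for a single leaf, and we proceed by induction.

Expand the right side of (2.6) as a sum over the non-empty sets $F$ of leaves that carry $a'^*$. We may pass to the quotient of Fock space with at most $k_s$ primed particles of each species $s$. On this quotient,

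$$\Big\|\sum_\alpha a'^*_\alpha\Psi_\alpha\Big\|^2\le k_s\sum_\alpha\|\Psi_\alpha\|^2$$

when $\alpha$ runs over modes of species $s$. A primed leaf thus has $[\,\cdot\,]$-norm at most $\sqrt{k_s}$. Its pointwise norm is at most $1$.

Let $T_F$ be the union of the paths from the root to $F$. The branches hanging from $T_F$ contain no primed leaves, and the induction hypothesis bounds them pointwise. We bound the $[\,\cdot\,]$-norms along $T_F$, moving from $F$ towards the root. At each vertex $v$, move one factor that meets $F$ to the left, which only changes a sign. Apply (2.4) with pointwise bounds on the other factors, and then Lemma 1(a) for the line leaving $v$. The vertex costs at most $\lambda_v'$.

The term $F$ is therefore bounded by $\prod_v\lambda_v'\prod_{T'}2^{|T'|}$, where $T'$ runs over the hanging branches. Finally,

$$\sum_F\prod_{T'}2^{|T'|}\le2^{|T|}.$$

Indeed, given $F$ and a subset of the edges of each $T'$, form the union of these subsets with the roots of the $T'$. This map into subsets of the edges of $T$ is injective, because $F$ is the set of leaves still connected to the root after those edges are cut. This proves (2.7).

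**Step 3: paths.** A path with branches attached to its vertices defines an operator $\mathcal P$. It is a product of lines, translations and multiplication operators. Hence $\|\mathcal P\|_\epsilon$ is at most the product of the norms of the lines, the pointwise norms of the branches, and the factors $(1+\epsilon\,\mathrm{diam}_v)^m$.

If the path begins and ends with a line, then $\nabla^a_\mu\mathcal P$ acts within a bounded range of frequencies. Its kernel is then bounded pointwise by $K\|\nabla_\mu^a\mathcal P\|$. Since $m>d+1$,

$$\sup_y\int\|\mathcal P(y,y')\|\,dy'\le K\beta^m\|\mathcal P\|_\epsilon.\tag{2.8}$$

**Step 4: large species.** For each species $s$ in a branch, perform the following procedure. Mark a vertex farthest from the root whose remaining subtree has more than $L$ leaves of species $s$, delete that subtree, and repeat. This marks at most $k_s/L$ vertices. Then also mark the last common ancestors of all marked vertices. The marked set $Z$ satisfies $|Z|\le2\sum_sk_s/L$.

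Fix the positions of the root point and of the vertices in $Z$. Each remaining component has at most $L$ leaves of any species. It is either a branch, or a path with branches that joins two fixed points. We bound the branches by (2.7), where now $\lambda_v'\le\lambda_v$. We integrate over the positions in $Z$ by (2.8). This costs

$$(K\beta^m)^{|Z|}\le K^{\sum_sk_s},$$

a constant per leaf. So, for large $A$, every branch is bounded pointwise by its weight.

Part (a) follows from Step 3, applied to the path between the two legs. For (b), the $\eta$ legs at each vertex combine to an even factor, and the diagram is a single vertex with branches attached. For (c), treat the legs as one more species. Their number is bounded by the number of remaining Grassmann generators. ∎

## 3 The renormalization group flow

Fix a momentum $p$, at which we shall compute $\mathcal G$. At step $j$ the measure is $d\mu_{f_j/D_j}\,e^{-V_j}$. We need $V_j$ only for electron fields with momenta in $\mathcal M_j=\mathrm{supp}f_j\cup\{\pm p\}$. Define

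$$-\log\int d\mu_{C_j}(\zeta)\,e^{-V_j(\psi+\zeta)}=\text{const}+\bar\psi\sigma_j\psi+V_{j+1}(\psi),\tag{3.1}$$

where $V_{j+1}$ has degree at least four. The form of the quadratic term follows from charge conservation and spin symmetry. Absorbing it into the remaining covariance $f_{j+1}/D_j$ produces $f_{j+1}/D_{j+1}$. For real $U$ the kernels are real and reflection invariant, so $D_{j+1}$ has the symmetries required in $(H_{j+1})$.

We write

$$V_j=\Gamma_j+\Theta_j+\mathcal I_j .$$

Here $\Gamma_j$ is a quartic kernel, $\Theta_j$ is a sum of diagrams with four legs, and $\mathcal I_j$ is a sum of diagrams with at least six legs. Initially $\Gamma_0=UP$, $\Theta_0=W_4$ and $\mathcal I_0=\sum_{n\ge3}W_{2n}$.

The kernel $\Gamma_j$ is *defined* by the second-order flow. For a quartic polynomial $Q$, let $Q^{(2)}$ be the part of $Q(\psi+\zeta)$ that is quadratic in $\zeta$. Using the truncated expectation with covariance $G$, set

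$$\mathcal B_G(Q,Q')=\tfrac12\langle Q^{(2)};Q'^{(2)}\rangle_G,\qquad\mathcal B_j=\mathcal B_{G_{j+1}}-\mathcal B_{G_j},$$

$$\Gamma_{j+1}=\Gamma_j-\mathcal B_j(\Gamma_j,\Gamma_j).\tag{3.2}$$

The bubble $\mathcal B_j$ contains one line $C_j$ and one line $C_i$ with $i\le j$. By Lemma 1(c),

$$\|\mathcal B_j(Q,Q')\|_{(j)}\le K\big(\|Q\|_{(j)}\|Q'\|_1+\|Q\|_1\|Q'\|_{(j)}\big).\tag{3.3}$$

**Proposition 3.** *Under $(H_j)$, $\|\Gamma_i\|_{(i)}\le K|U|$ for $i\le j+1$. If $j+1=J$, the coefficient of $\beta\ell^d\,\bar hh$ in $\Gamma_J$ is*

$$\frac U{1+U\|G_J\|_2^2}+o(U^2L).$$

This is the only place where $\tau<1$ is used. We prove it in Section 3.3.

### 3.1 Scaling of diagrams

The tree formula [12] expresses the left side of (3.1) as

$$\sum_{N\ge1}\frac{(-1)^{N+1}}{N!}\sum_T\int d\mathbb P_T\ \mathbb E\Big[\prod_{\{a,b\}\in T}\partial_aC_j\partial_b\ \prod_{a=1}^NV_j(\psi+\zeta_a)\Big].\tag{3.4}$$

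Here $T$ runs over the trees on $N$ labelled points. The operator $\partial_aC_j\partial_b$ joins a leg of copy $a$ to a leg of copy $b$ by a line. The probability measure $\mathbb P_T$ selects unit vectors $\mathbf n_a$, and the fields $\zeta_a,\zeta_b$ have covariance $\mathbf n_a\cdot\mathbf n_b\,C_j$. Thus (3.4) is a sum of diagrams, each with at most one new species.

Every such diagram is a tree of *blocks*, each with a *grade*:

- a vertex of some $\Gamma_i$, of grade $(1,0)$;
- a vertex of $W_{2n}$ with $n\ge3$, of grade $(n-1,0)$;
- a diagram of some $\Theta_i$, of grade $(0,1)$.

The grade of a diagram is the sum of the grades of its blocks. Put $\gamma_j=(A\epsilon_j)^{1/2}$ and $r_j=20\gamma_j$.

**Lemma 4.** *Assume $(H_j)$ and $w(\Theta_i)\le\theta$ for $i\le j$. The diagrams in (3.4) of grade $(n,n')$ with $l$ legs have total weight at most*

$$K\epsilon_j^2\,r_{j+1}^{-l}\,(K|U|)^n(K\theta)^{n'}\min(4n+4n',L)^{(n+3n')/2}.$$

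*The constant $K$ does not depend on $\theta$.*

*Proof.* Define the *bare* weight by keeping only those factors $\lambda_v$ that the blocks had when they were formed. Multiply the bare weight of each diagram by $(c/|U|)^n(c/\theta)^{n'}$, where $c$ is a small constant.

Let $M(r)$ be the generating function of these weights for $V_j$, with a factor $r$ per leg. Write $M(r_j)=\epsilon_j^2x_j$ and $x_j=q_j+I_j$, where $q_j$ comes from four legs and $I_j$ from six or more. By Proposition 3 and (1.3), we can choose $c$ so that $q_i\le\frac14$ for all $i\le j$ and $I_0\le\frac14$.

There are $(N-2)!/\prod(d_a-1)!$ trees with degrees $d_a$, and $\sum_a(d_a-1)=N-2$. The generating function for (3.4) is therefore at most

$$M(r+\gamma_j)+\sum_{N\ge2}(A/\epsilon_j)^{N-1}\gamma_j^{2-N}M'(r+2\gamma_j)^N.$$

Take $r=r_{j+1}=10\gamma_j$. Then $M'(12\gamma_j)\le M(r_j)/8\gamma_j$, so the sum over $N$ is at most $\epsilon_j^2\sum_{N\ge2}(x_j/8)^N$. For $x_j\le\frac12$ this gives

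$$I_{j+1}\le16\,(0.55)^6I_j+\tfrac12x_j^2\le\tfrac12I_j+\tfrac12x_j^2 .$$

By induction $I_j\le\frac14$, and the whole generating function is at most $\epsilon_j^2$. This proves the bound for the bare weights.

It remains to restore the factors $\lambda_v$. A diagram of grade $(n,n')$ has at most $4n+4n'$ leaves that were created after its blocks were formed. A $\Theta$-block that is joined to another block has used one leg for a line, so at most three of its vertices carry such leaves. Hence at most $n+3n'$ vertices acquire a new factor $\lambda_v$. A diagram consisting of a single $\Theta$-block acquires at most a constant factor. ∎

Suppose that $\theta\le|U|^{7/4}$. Then $|U|L^{1/2}$ and $\theta L^{3/2}$ are $O(L^{-1/4})$, so the sum over grades converges. It is dominated by its lowest terms: for a bounded number of factors, use $4n+4n'$ in place of $L$.

By Proposition 2(c), the series (3.4) converges absolutely. Replace $V_j$ by $zV_j$ with $|z|\le1$. The identity (3.1) then holds as a power series in $z$, and both sides of its exponentiated form converge. So (3.4) is the exact effective interaction.

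### 3.2 Integrating out the modes of one scale

We now show by induction that $(H_j)$ holds with $\kappa$ replaced by $K|U|$, and that $w(\Theta_j)\le KU^2$. For $j=0$ this follows from (1.3).

**Four legs.** The grades $(1,0)$ and $(0,1)$ reproduce $\Gamma_j$ and $\Theta_j$. By Lemma 4, all other grades except $(2,0)$ have total weight at most $K(|U|^3+|U|\theta)$. Grade $(2,0)$ contains three kinds of diagrams.

1. *A vertex of $W_6$ with two leaves.* These have weight at most $KU^2\epsilon_j$.

2. *Two vertices of $\Gamma_i$, joined by a line of scale $i\le j$, with one leaf of scale $j$ on each.* These diagrams sum to $-\mathcal B_j(\Gamma_j,\Gamma_j)$, except that the term containing $C_i$ has $\Gamma_i$ in place of $\Gamma_j$. By Lemma 1(c) and (3.3), the difference is a kernel of norm at most $K\sum_i4^{i-j}(j-i)|U|^3\le K|U|^3$. We put this kernel into $\Theta_{j+1}$ and the main term into $\Gamma_{j+1}$.

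3. *The same pair of vertices, with both leaves on one vertex.* These have weight at most $KU^2\epsilon_j/\epsilon_i$. The line carries the momentum of an electron leg, and $C_i$ vanishes on $\mathrm{supp}f_{i+2}$. From step $i+2$ on we may therefore drop them, unless $C_i(p)\ne0$. That exception occurs for at most two values of $i$. The terms of this kind present in any $\Theta_j$ thus have total weight at most $KU^2$.

Let $\Theta_j'$ be $\Theta_j$ without the terms of the third kind. Set $\theta_j=\max_{i\le j}w(\Theta'_i)+KU^2$, so that $w(\Theta_i)\le\theta_j$ for $i\le j$. As long as $\theta_j\le|U|^{7/4}$,

$$\theta_{j+1}\le(1+K|U|)\,\theta_j+K\big(|U|^3+U^2\epsilon_j\big).$$

Since $|U|J\le K$, we obtain

$$\theta_{j+1}\le KU^2.\tag{3.5}$$

In particular, the condition on $\theta$ is reproduced.

**Two legs.** All grades other than $(1,0)$ have total weight at most $KU^2\epsilon_j$. Grade $(1,0)$ is the tadpole of $\Gamma_j$, of weight at most $K|U|\epsilon_j$. The local kernel $\Gamma_0$ gives a constant symbol. By (3.3), the first moment of $\Gamma_j-\Gamma_0$ is at most $\sum_{i<j}KU^2/\epsilon_i\le KU^2/\epsilon_j$. Together with $|C_j(x)|\le K\epsilon_j$ and Proposition 2(a), this gives

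$$\|\sigma_j\|_{\epsilon_j}\le K|U|\epsilon_j,\qquad|\nabla_\mu\sigma_j|\le KU^2.\tag{3.6}$$

Insert these bounds into $D_{j+1}-D_{-1}=\sum_{i\le j}f_{i+1}\sigma_i$. For differences of order $a\ge2$, the sum is geometric and is at most $K|U|\epsilon_j^{1-a}$.

For $a=1$, the terms containing $\nabla\sigma_i$ add up to at most $K|U|+KU^2J\le K|U|$. Each term containing $\nabla f_{i+1}$ is $O(U)$. It vanishes unless $\epsilon_i$ is comparable to $|D_j(k)|$, so only a bounded number of such terms contribute at each $k$.

This proves $(H_{j+1})$ with $\kappa$ replaced by $K|U|\ll L^{-1/2}$, and closes the induction.

### 3.3 The BCS channel

We now prove Proposition 3. The method is to solve (3.2) approximately by ladders and to show that the crossed terms are small.

**Ladders.** Collect the six local bilinears in a vector

$$b=\big(\Delta+h,\ \bar\Delta+\bar h,\ \bar\psi_\uparrow\psi_\uparrow,\ \bar\psi_\downarrow\psi_\downarrow,\ \bar\psi_\uparrow\psi_\downarrow,\ \bar\psi_\downarrow\psi_\uparrow\big).$$

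Let $b^0$ be the same vector without $h$ and $\bar h$. Then $P^{(2)}=\int b^0(\zeta)\cdot\omega\,b(\psi)$. The matrix $\omega$ exchanges the two entries of each consecutive pair, with signs $+,+,-$.

The matrix $\pi_j(x-y)=\langle b^0(x);b^0(y)\rangle_{G_j}$ has one non-zero entry in each row, of the form $\pm G_j(x-y)G_j(\pm(x-y))$. Its $L^1$ norm, as a maximal row sum, is at most $\|G_j\|_2^2$. By Lemma 1(d), $|U|\,\|G_j\|_2^2\le(1+\tau)/2<1$. In the convolution algebra we may therefore define

$$t_j=U\omega(1+U\pi_j\omega)^{-1},\qquad\phi_j=t_j-U\omega=-Ut_j\pi_j\omega,$$

$$\tilde\Gamma_j=UP+\tfrac12\int b\cdot\phi_j*b .$$

We have $\|t_j\|_1+\|\tilde\Gamma_j\|_1\le K|U|$ and $\tilde\Gamma_0=\Gamma_0$. Since $G_j(x)$ is real, the coefficient of $\beta\ell^d\,\bar hh$ in $\tilde\Gamma_j$ is $U/(1+U\|G_j\|_2^2)$.

Split $\tilde\Gamma_j^{(2)}=Y+X$. The direct part is $Y=\int b^0(\zeta)\cdot t_j*b(\psi)$. In the crossed part $X$, each of the two bilinears joined by $\phi_j$ contains one $\zeta$. The $YY$ part of $\mathcal B_j(\tilde\Gamma_j,\tilde\Gamma_j)$ is

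$$\tfrac12\int b\cdot t_j(\pi_{j+1}-\pi_j)t_j*b .$$

On the other hand, $t_{j+1}-t_j=-t_j(\pi_{j+1}-\pi_j)t_{j+1}$, and $\|\pi_{j+1}-\pi_j\|_1\le K$ by Lemma 1(c). Thus $\tilde\Gamma_j$ solves (3.2) up to $O(|U|^3)$ in $\|\cdot\|_1$ and up to bubbles that contain $X$.

**Patches.** Fix a small $\delta>0$, independent of $\beta$. In the rest of this section, $K$ does not depend on $\delta$, while $K_\delta$ may.

Let $\varphi_q(\vec k)$ be a smooth cutoff, equal to $1$ within distance $\delta$ of $q$ and to $0$ beyond $2\delta$. Its kernel has $L^1$ norm at most $K$. For a quartic kernel define

$$|Q|=\sup_{q_1,\dots,q_4}\|\varphi_{q_1}\cdots\varphi_{q_4}Q\|_1,$$

with one cutoff on each leg. Then $K_\delta^{-1}\|Q\|_1\le|Q|\le K\|Q\|_1$.

Write $C_i=\sum_\alpha C_i^\alpha$, using a smooth partition of unity whose elements are supported within $\delta$ of grid points $q_\alpha$. If $\epsilon_i\le\delta$, only the $O(\delta^{1-d})$ patches within $K\delta$ of $S$ contribute. We sum over these patches only. The momentum support of $C_i^\alpha$ has measure at most $K\epsilon_i^2\delta^{d-1}$. The proof of Lemma 1(c) therefore gives

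$$\sup_z\int|C_i^\alpha(x)||C_j^{\alpha'}(z\pm x)|\,dx\le K\delta^{d-1}4^{i-j}\qquad(i\le j,\ \epsilon_i\le\delta).\tag{3.7}$$

In a bubble with fixed external cutoffs, the cutoffs belonging to $\alpha$ and $\alpha'$ can be moved onto the two vertices. Momentum conservation leaves $O(1)$ values of $\alpha'$ for each $\alpha$, and conversely. The scales with $\epsilon_i>\delta$ are handled by Lemma 1(c). Hence

$$|\mathcal B_j(Q,Q')|\le(K+K_\delta4^{-j})\,|Q|\,|Q'|.\tag{3.8}$$

**Crossed terms.** Restrict $\pi_j$ smoothly to momenta within $K\delta$ of a point $q$. By (3.7), summed over the two scales, its $L^1$ norm is at most $KL\,\nu(q)+K_\delta$, where

$$\nu(q)=\delta^{d-1}\,\#\{\alpha:\mathrm{dist}(q+q_\alpha,S)\le K\delta\}.$$

Signs of momenta play no role, because $S=-S$. Since $\phi_j=-Ut_j\pi_j\omega$, the corresponding restriction of $\phi_j$ has norm at most $U^2(KL\,\nu(q)+K_\delta)$.

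In a bubble containing $X$, the kernel $\phi_j$ carries the sum of one external and one internal momentum. It is thus restricted to a neighbourhood of $q_1\pm q_\alpha$. Repeating the proof of (3.8), we bound the patch norm of these bubbles by

$$K|U|^3L\,\bar\nu(\delta)+K_\delta\big(|U|^3+4^{-j}U^2\big),\qquad\bar\nu(\delta)=\sup_q\ \delta^{d-1}\sum_\alpha\nu(q+q_\alpha).\tag{3.9}$$

We claim that $\bar\nu(\delta)\to0$ as $\delta\to0$. Up to a constant, $\bar\nu(\delta)$ is at most the supremum over $q$ of the measure of

$$\{(\vec k,\vec k')\in S\times S:\mathrm{dist}(q+\vec k+\vec k',S)\le K\delta\}.$$

This measure is upper semicontinuous in $q$ and decreases with $\delta$. By Dini's theorem, it suffices to show that, for each $q$, the zero set of $e(q+\vec k+\vec k')$ in $S\times S$ is null.

If it were not, this analytic function would vanish on an open subset of $S\times S$. There the non-zero vector $\nabla e(q+\vec k+\vec k')$ would be normal to $S$ at both $\vec k$ and $\vec k'$. Fixing $\vec k'$, we would find an open piece of $S$ with constant normal. This contradicts our assumption on $S$.

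**Conclusion.** Let $\mathcal E_j=\Gamma_j-\tilde\Gamma_j$. As long as $|\mathcal E_j|\le|U|$, (3.8) and (3.9) give

$$|\mathcal E_{j+1}|\le\big(1+K|U|+K_\delta4^{-j}|U|\big)|\mathcal E_j|+K|U|^3L\bar\nu(\delta)+K_\delta\big(|U|^3+4^{-j}U^2\big).$$

Since $\mathcal E_0=0$ and $|U|J\le K$, for large $\beta$ we obtain

$$|\mathcal E_{j+1}|\le K\bar\nu(\delta)\,U^2L+K_\delta U^2.\tag{3.10}$$

If $\delta$ is small and then $\beta$ is large, the right side is at most $|U|$. So the argument continues through all scales.

One fixed choice of $\delta$ gives $\|\Gamma_i\|_1\le K|U|$. By (3.3), $\|\Gamma_{i+1}\|_{(i+1)}\le(1+K|U|)\|\Gamma_i\|_{(i)}$, which gives the weighted bound. The kernels $\Gamma_i$ do not depend on $\delta$, and the patch norm bounds every value of the Fourier transform. Letting $\beta\to\infty$ and then $\delta\to0$ in (3.10) proves the second statement of Proposition 3. ∎

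## 4 The normal phase above the BCS temperature

We can now prove the theorem. We assume $U\neq0$; for $U=0$, the computation in Lemma 1(d) gives the result.

**The susceptibility.** At step $J$ no modes remain. The left side of (1.2) therefore equals $V_J$ at $\psi=0$, up to a constant. The part $\mathcal I_J$ vanishes there, because $\eta$ has only four generators. By Proposition 2(b) and (3.5), $\Theta_J$ contributes $O(U^2)$ per unit volume. Proposition 3 now gives

$$U-U^2\chi=\frac U{1+U\|G_J\|_2^2}+o(U^2L).$$

Dividing by $U^2$ and using Lemma 1(d) proves (a).

**The two-point function.** Let $j\ge-1$ be the first index with $f_{j+1}(p)<1$. Then $f_j(p)=1$, $|D_j(p)|\ge\epsilon_{j+1}$ and $f_{j+2}(p)=0$. The earlier steps do not integrate the mode $p$. Hence

$$\mathcal G(p)=D_j^{-1}-D_j^{-2}\Sigma_j ,$$

where $\Sigma_i$ is the quadratic part, at momentum $p$, of $-\log\int d\mu_{f_i/D_i}(\psi)\,e^{-V_i(\psi+\psi')}$ as a function of $\psi'$. (For $i=-1$, take $V_{-1}=UP$.)

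Completing the square after (3.1) gives

$$\Sigma_i=z_i\sigma_i+z_i^2\,\Sigma_{i+1},\qquad z_i=D_i/D_{i+1},\qquad\Sigma_J=0 .$$

At $p$ we have $z_j=1+O(U)$, and $z_i=1$ for $i>j$. By (3.6), $|\Sigma_j|\le K|U|\epsilon_j$. Therefore $\mathcal G(p)=(1+O(U))/D_J(p)$.

The function $D_J$ does not depend on the choice of $p$, since $f_{i+1}\sigma_i$ is determined by the exact effective interaction. With $E=\mathrm{Re}\,D_J(\pi/\beta,\cdot)$, the bounds of Section 3.2 give $|D_J-(-ik_0+E)|\le K|U||k_0|$. This proves (b). ∎

**Consequences.** A bound on $\chi$ that is uniform in the volume excludes long-range order of the pair field. This follows from the Falk–Bruch inequality [14], since the relevant double commutator is $O(\ell^d)$. For bounded $\beta$ and small $U$, the ordinary tree expansion bounds $\chi$. Hence, as $U\to0^-$, the critical temperature for this order satisfies

$$T_c\le\exp\Big(-\frac{1-o(1)}{\rho|U|}\Big),$$

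which is the BCS exponent.

The threshold $\tau=1$ cannot be raised. At $U\rho\log\beta=-\tau$ we have $\chi/\log\beta\to\rho/(1-\tau)$, so the bound $\chi=O(\log\beta)$ fails as $\tau\uparrow1$.

The half-filled cubic lattice in $d=3$ satisfies our assumptions. For even $\ell$, a particle–hole transformation of one spin species reverses the sign of $U$ and turns $\chi$ into the staggered transverse spin susceptibility. For $U>0$ that susceptibility is therefore $\rho L(1+o(1))/(1-U\rho L)$ in the range of the theorem, and the Néel temperature obeys the same bound as $T_c$.

**What is not proved.** We treat on-site interactions on a lattice, not the general continuum potentials of [1]. We do not prove long-range order below the BCS temperature, analyticity in $U$, or the second-derivative bounds on the self-energy obtained in [3]. For repulsive coupling without nesting, the normal phase should persist far beyond $U\rho\log\beta=1$, down to the Kohn–Luttinger scale. Our ladder estimate uses absolute values and does not reach that regime.
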